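\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\RO{\mathcal{RO}}
\newcommand\CH{{\sf CH}}
\newcommand\ZFC{{\sf ZFC}}
\newcommand\PP{\mathbb{P}}
\newcommand\bw{\beta\omega}
\newcommand\tv[1]{[\![#1]\!]}
\newcommand\rest{{\upharpoonright}}

\begin{document}

\title[A normality point of $\bw$]{Normal de Vries extensions and a normality point of $\bw$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-compact minimal de Vries extensions of the powerset of $\omega$ correspond to the spaces $\bw\setminus\{p\}$, where $p$ is a free ultrafilter. Under the Continuum Hypothesis none of these spaces is normal, and it is an old problem whether this is a theorem of $\ZFC$. We prove that it is not. Every model of the Continuum Hypothesis has a cardinal-preserving forcing extension with a selective ultrafilter $p$ for which both $\bw\setminus\{p\}$ and $\omega^*\setminus\{p\}$ are normal. In this extension $p$ is not a butterfly point of $\omega^*$. This answers two questions from the problem list of Hart and van Mill.
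\end{abstract}

\maketitle

\section{Introduction}

Normality and local compactness can both be read off from the compactifications of a completely regular space. A space is normal exactly when its disjoint closed sets have disjoint closures in the largest compactification, and it is locally compact exactly when it has a least compactification. Building on de Vries duality \cite{deV62}, Bezhanishvili, Morandi, and Olberding \cite{BMO18a,BMO18b} encoded compactifications algebraically as de Vries extensions. They isolated the \emph{normal} extensions, which describe Stone-\v{C}ech compactifications of normal spaces, and the \emph{minimal} extensions, which in the non-compact case describe one-point compactifications.

How these two conditions interact is not understood even for the de Vries algebra $(\wp(\omega),\subseteq)$. Its dual space is $\bw$, and its non-compact minimal extensions correspond to the spaces $\bw\setminus\{p\}$ with $p\in\omega^*=\bw\setminus\omega$. To ask whether one of these extensions is normal is therefore to ask whether some $\bw\setminus\{p\}$ is normal. This is the classical problem of non-normality points.

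Work on the problem goes back to the 1960s. Under the Continuum Hypothesis ($\CH$), neither $\omega^*\setminus\{p\}$ nor $\bw\setminus\{p\}$ is normal for any $p\in\omega^*$. This was shown in \cite{Gil67,CN68} when $p$ is not a $P$-point, and the remaining case is due to Rajagopalan \cite{Raj72} and Warren \cite{War72}. In $\ZFC$ non-normality is known for special points, such as the limit points of countable discrete subsets of $\omega^*$ \cite{BS80}. The usual way to prove that $\bw\setminus\{p\}$ is not normal is to show that $p$ is a \emph{butterfly point}, that is, the only common accumulation point of two disjoint subsets of $\omega^*$. Be\v{s}lagi\'c and van Douwen \cite{BvD90} showed that, consistently with any cardinal arithmetic, all points of $\omega^*$ are butterfly points. Hart and van Mill included the problem in \cite{HvM90}. In their updated list \cite[Sec.~3, Questions~13 and~14]{HvM24} they ask for which $p$ the two spaces are non-normal, and whether a non-butterfly point can exist.

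The results just mentioned all give non-normality. We show that the opposite can happen.

\begin{theorem}\label{thm: main}
Assume $\CH$. There is a cardinal-preserving forcing extension in which $2^{\aleph_0}=\aleph_2$ and there is a selective ultrafilter $p$ on $\omega$ such that
\begin{enumerate}
\item $\bw\setminus\{p\}$ and $\omega^*\setminus\{p\}$ are normal;
\item $p$ is not a butterfly point.
\end{enumerate}
\end{theorem}

Thus, the statement that every point of $\omega^*$ is a non-normality point is independent of $\ZFC$, and no large cardinals are needed to see this.

The proof imitates the ordinal space $\omega_2$, in which any two unbounded closed sets meet. We add sets $A_\alpha\subseteq\omega$ for $\alpha<\omega_2$, together with a filter of ground model sets modulo which they decrease. This filter and the sets $A_\alpha$ generate $p$. For $\gamma<\omega_2$ of cofinality $\omega_1$, the same filter and the differences $A_\alpha\setminus A_\gamma$ ($\alpha<\gamma$) generate another ultrafilter $q_\gamma$. The main point is that \emph{every} closed subset of $\bw$ accumulating at $p$ contains $q_\gamma$ for all such $\gamma$ in a closed unbounded set.

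We proceed as follows. Section~2 translates the problem into a statement about closed sets and records a partition lemma for variable words. Section~3 defines the forcing and establishes fusion. In Section~4 the partition lemma is used to prove that $p$ and the $q_\gamma$ are ultrafilters. Section~5 contains an amalgamation lemma, from which normality follows. In Section~6 we verify that cardinals are preserved and that $p$ is selective.

Several ingredients are borrowed. The conditions are relatives of Silver conditions in which free entries are tied together, as in the variable words of Carlson and Simpson \cite{CS84}. The fusion follows the usual pattern for countable support products of tree forcings (see \cite{Bau85}). The partition lemma is a known version of the Carlson--Simpson lemma (see \cite{Kar13}), which we prove by the method of Bergelson, Blass, and Hindman \cite{BBH94}. Forcing with partial functions has also been used to control how a point of $\omega^*$ is approached in the work of Dow and Shelah on tie-points \cite{DS08}, where the aim is to produce special butterfly points.

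\section{De Vries extensions and variable words}

This section collects the background that does not involve forcing. For $X\subseteq\omega$, we write $\overline X$ for the clopen set of ultrafilters containing $X$.

\subsection{Normal and minimal de Vries extensions}

Up to isomorphism, a de Vries algebra is the algebra $\RO(Y)$ of regular open subsets of a compact Hausdorff space $Y$, where $U\prec V$ means that $V$ contains the closure of $U$ \cite{deV62}. Up to isomorphism, a de Vries extension is a map $e^{-1}:\RO(Y)\to\wp(X)$, where $e:X\to Y$ is a compactification \cite{BMO18a}. Normal, compact, and minimal extensions are defined algebraically in \cite{BMO18b}. We only need what these notions mean topologically.

\begin{theorem}\label{thm: BMO}
\cite[Thms.~3.2 and~6.3]{BMO18b} Let $e:X\to Y$ be a compactification.
\begin{enumerate}
\item $e^{-1}$ is normal iff $X$ is normal and $e$ is the Stone-\v{C}ech compactification of $X$.
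\item $e^{-1}$ is minimal and not compact iff $X$ is locally compact and not compact, and $e$ is the one-point compactification of $X$.
\end{enumerate}
\end{theorem}

The de Vries algebra of $\bw$ is isomorphic to $(\wp(\omega),\subseteq)$. By Theorem~\ref{thm: BMO}(2), its non-compact minimal extensions are, up to isomorphism, the maps
\[
\varepsilon_p:\wp(\omega)\to\wp(\bw\setminus\{p\}),\qquad \varepsilon_p(X)=\overline X\setminus\{p\}\qquad(p\in\omega^*).
\]
The topological part of the next proposition is well known.

\begin{proposition}\label{prop: translation}
For $p\in\omega^*$, the following are equivalent.
\begin{enumerate}
\item $\varepsilon_p$ is a normal de Vries extension.
\item $\bw\setminus\{p\}$ is normal.
\item Any two closed subsets of $\bw$ that accumulate at $p$ have a common point other than $p$.
\end{enumerate}
If these hold, then $\omega^*\setminus\{p\}$ is normal and $p$ is not a butterfly point.
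\end{proposition}

\begin{proof}
Let $Z=\bw\setminus\{p\}$. Since $\omega\subseteq Z\subseteq\bw$, we have $\beta Z=\bw$. So (1)$\Leftrightarrow$(2) by Theorem~\ref{thm: BMO}(1).

(2)$\Rightarrow$(3). Disjoint closed subsets of a normal space have disjoint closures in its Stone-\v{C}ech compactification \cite[Cor.~3.6.4]{Eng89}.

(3)$\Rightarrow$(2). By (3), one of any two disjoint closed subsets of $Z$ is closed in $\bw$, and hence compact. As $Z$ is regular, the two sets have disjoint neighborhoods.

Suppose these conditions hold. Then $\omega^*\setminus\{p\}$ is normal because it is closed in $Z$. Let $p$ be an accumulation point of $S\subseteq\omega^*$. Each clopen neighborhood of $p$ contains an infinite subset of $S$. Since $\bw$ has no nontrivial convergent sequences, this subset has an accumulation point other than $p$. Thus, the closed set of accumulation points of $S$ accumulates at $p$. Applying (3) to two such sets shows that $p$ is not a butterfly point.
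\end{proof}

\subsection{Variable words}

Let $\Sigma$ be a set and let $v\notin\Sigma$. A \emph{variable word} is a finite word $w$ over $\Sigma\cup\{v\}$ in which $v$ occurs. For $s\in\Sigma$, let $w(s)$ be the result of replacing every $v$ by $s$.

\begin{lemma}\label{lem: words}
Let $\Sigma$ be the union of nonempty finite sets $\Sigma_0,\Sigma_1,\dots$, and let $c$ be a coloring of the nonempty finite words over $\Sigma$ with colors $0$ and $1$. Then there are a color $i$, a nonempty word $u$ over $\Sigma$, and variable words $w_0,w_1,\dots$, each beginning with $v$, such that
\[
c\big(u\,w_0(s_0)\cdots w_{m-1}(s_{m-1})\big)=i
\]
whenever $m\ge0$ and $s_j\in\Sigma_j$ for $j<m$.
\end{lemma}

\begin{proof}
Let $W$ and $T$ be the semigroups of nonempty words over $\Sigma$ and over $\Sigma\cup\{v\}$. We use standard facts about the compact right topological semigroups $\beta W\subseteq\beta T$ \cite[Chs.~1, 2, and~4]{HS12}. Choose a minimal idempotent $e$ of $\beta W$, and a minimal idempotent $d$ of $\beta T$ with $d\le e$. The variable words form an ideal of $T$, so their closure is an ideal of $\beta T$ and contains $d$. For $s\in\Sigma$, the map $w\mapsto w(s)$ extends to a homomorphism $\beta T\to\beta W$ that fixes $\beta W$. It sends $d$ to an idempotent below $e$, and hence to $e$. Therefore,
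\begin{equation}\label{eq: subst}
X\in e\ \mbox{ implies }\ \{w\mid w(s)\in X\}\in d\quad\mbox{for each } s\in\Sigma.
\end{equation}

For a variable word $w$, let $w^-$ be its (possibly empty) part before the first $v$. For $z\in W$, let $c'(z)$ be the value that $c(zw^-)$ takes for $d$-almost all $w$. Choose $i$ so that $X=\{z\mid c'(z)=i\}\in e$. Write $z^{-1}X=\{z'\in W\mid zz'\in X\}$ and set $X^\star=\{z\in X\mid z^{-1}X\in e\}$. Since $e$ is idempotent, $X^\star\in e$ and $z^{-1}X^\star\in e$ for each $z\in X^\star$.

Fix $u_0\in X^\star$. We choose variable words $y_0,y_1,\dots$ so that each of the finite sets
\[
U_m=\{u_0\,y_0(s_0)\cdots y_{m-1}(s_{m-1})\mid s_j\in\Sigma_j\}
\]
is contained in $X^\star$. Given $U_m\subseteq X^\star$, it follows from \eqref{eq: subst} and the definition of $c'$ that $d$-almost every variable word $y$ satisfies $zy(s)\in X^\star$ and $c(zy^-)=i$ for all $z\in U_m$ and $s\in\Sigma_m$. Let $y_m$ be such a word.

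Write $y_m=y_m^-y_m^+$, and set $u=u_0y_0^-$ and $w_m=y_m^+y_{m+1}^-$. Then $w_m$ begins with $v$. Each word in the statement has the form $zy_m^-$ with $z\in U_m$, so it has color $i$.
\end{proof}

\section{The forcing}

In this section we define the forcing notion $\PP$ and develop its basic properties. From now on the ground model $V$ satisfies $\CH$, and $\kappa$ is the ordinal $\omega_2$ of $V$. We write $\tv{\alpha<s}$ for the number that is $1$ if $\alpha<s$ and $0$ otherwise. Our reference for forcing is \cite{Kun80}.

\subsection{Conditions}

A condition is a partly filled $0$--$1$ matrix whose rows are indexed by ordinals and whose columns are indexed by $\omega$. The columns are grouped into blocks. All free entries in a block are filled at once by choosing an ordinal: those in the rows below it become $1$ and the others become $0$.

\begin{definition}\label{def: P}
\begin{enumerate}
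\item[]
\item A \emph{condition} is a quadruple $r=(a,C,\Lambda,f)$ satisfying the following axioms:
\begin{enumerate}
\item[(P1)] $a\subseteq\kappa$ is countable, $0\in a$, and $C\subseteq\omega$ is infinite.
\item[(P2)] $f:a\times\omega\to\{0,1,*\}$, and $f(\alpha,j)\ne *$ if $j<\min C$.
\item[(P3)] For $k\in C$, the set $\Lambda(k)\subseteq a\cup\{\kappa\}$ is finite and contains $0$ and $\kappa$, and $f(\alpha,k)=*$ for each $\alpha\in\Lambda(k)\cap a$.
\item[(P4)] Each $\alpha\in a$ belongs to $\Lambda(k)$ for all but finitely many $k\in C$.
\end{enumerate}
\item We call $a$ the \emph{support} of $r$, the elements of $C$ the \emph{marked points}, and the elements of $\Lambda(k)$ the \emph{states} at $k$. A \emph{cell} is an element of $a\times\omega$, and it is \emph{free} if $f$ takes the value $*$ there. The \emph{block} of $k\in C$ is $a\times[k,k^+)$, where $k^+$ is the next element of $C$.
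\item A \emph{selection} is a function $s\in\prod_{k\in C}\Lambda(k)$. It determines a matrix $x_s:a\times\omega\to\{0,1\}$, which agrees with $f$ on the cells that are not free, and is given by
\[
x_s(\alpha,j)=\tv{\alpha<s(k)}
\]
on the free cells in the block of $k$. Let $[r]$ be the set of all matrices $x_s$.
\item Let $\PP$ be the set of conditions. We write $a_r,C_r,\Lambda_r,f_r$ for the components of $r$, and set $r'\le r$ provided $a_{r'}\supseteq a_r$, $C_{r'}\subseteq C_r$, and $x\rest(a_r\times\omega)\in[r]$ for each $x\in[r']$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem: basic}
The following observations will be used without further mention.
\begin{enumerate}
\item Membership in $[r]$ can be checked block by block. That is, $x\in[r]$ iff $x$ agrees with $f$ on the columns below $\min C$, and agrees on each block with some element of $[r]$.
\item By (P3), the state $s(k)$ can be recovered from the values $x_s(\alpha,k)$ with $\alpha\in\Lambda(k)\cap a$.
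\item Since $0,\kappa\in\Lambda(k)$, a free cell takes both values on $[r]$. Therefore, if $r'\le r$, then a cell that is not free in $r$ is not free in $r'$, and it has the same value in both.
\end{enumerate}
\end{remark}

\begin{definition}\label{def: operations}
Let $r=(a,C,\Lambda,f)$ be a condition.
\begin{enumerate}
\item For a finite set $E\subseteq\kappa+1$, we call $r$ \emph{$E$-ready} if $E\subseteq\Lambda(k)$ for all $k\in C$.
\item (Fixing states.) Let $B\subseteq C$ with $C\setminus B$ infinite, and let $\sigma\in\prod_{k\in B}\Lambda(k)$. The condition $r^\sigma$ is obtained by writing $\tv{\alpha<\sigma(k)}$ in each free cell $(\alpha,j)$ of the block of each $k\in B$, and then removing $B$ from the marked points. A finite sequence of states is regarded as a function on an initial segment of $C$.
\item (Adding a row.) Let $\delta\in\kappa\setminus a$, let $\eta$ be the least element of $a\cup\{\kappa\}$ above $\delta$, and suppose $r$ is $\{\eta\}$-ready. The condition $r+\delta$ has support $a\cup\{\delta\}$, marked points $C$, and states $\Lambda(k)\cup\{\delta\}$. Its old rows are unchanged, and its new row is $*$ at the points of $C$ and $0$ elsewhere.
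\end{enumerate}
\end{definition}

Clearly $r^\sigma\le r$. Also $r+\delta\le r$, because on the old rows the state $\delta$ has the same effect as the state $\eta$. By (P4), if $E\subseteq a\cup\{\kappa\}$ is finite, then fixing finitely many states makes $r$ $E$-ready. Combining the two operations, we see that the $E$-ready conditions are dense for each finite $E\subseteq\kappa+1$. Moreover, every infinite subset of $C_r$ is the set of marked points of some extension of $r$.

\subsection{The generic sets}

Let $G$ be $\PP$-generic over $V$. For each $(\alpha,j)\in\kappa\times\omega$, densely many conditions assign a value $0$ or $1$ to $(\alpha,j)$, and compatible conditions cannot assign different values. So $G$ determines a matrix $x_G:\kappa\times\omega\to\{0,1\}$. We set
\[
A_\alpha=\{j\in\omega\mid x_G(\alpha,j)=1\}\quad(\alpha<\kappa),\qquad A_\kappa=\varnothing.
\]
We use the same symbols for the canonical names of these sets.

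\begin{lemma}\label{lem: generic}
Let $r\in G$. In $V[G]$ there is a unique selection $s_r$ for $r$ with $x_G\rest(a_r\times\omega)=x_{s_r}$. Moreover:
\begin{enumerate}
\item If $\sigma$ is a finite initial segment of $s_r$, then $r^\sigma\in G$.
\item If $k\in C_r$ and $\alpha\in\Lambda_r(k)$, then $k\in A_\alpha$ iff $\alpha<s_r(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k\in C_r$. By density, there is $r'\in G$ with $r'\le r$ and $\min C_{r'}\ge k$. Every element of $[r']$ agrees with $x_G$ on $a_r\times[0,k)$. As $r'\le r$, this part of $x_G$ is given by a unique sequence $\sigma$ of states at the points of $C_r$ below $k$, and $r'\le r^\sigma$. This yields $s_r$ and proves (1). Statement (2) follows from (P3) if $\alpha<\kappa$, and is trivial if $\alpha=\kappa$.
\end{proof}

We call $s_r(k)$ the \emph{generic state} of $r$ at $k$.

\subsection{Fusion}

Let $k_0<k_1<\cdots$ be the marked points of $r$. Write $r'\le_n r$ if $r'\le r$, the first $n$ marked points of $r'$ are $k_0,\dots,k_{n-1}$, and each of these points has the same states, and the same free cells in its block, in $r'$ as in $r$. This relation is transitive and becomes stronger as $n$ increases. If $r'\le_n r$, then $(r')^\sigma\le r^\sigma$ for each $\sigma\in\prod_{i<n}\Lambda_r(k_i)$.

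\begin{lemma}\label{lem: step}
If $D$ is open and dense below $r$ and $n\ge1$, then there is $r'\le_n r$ such that $(r')^\sigma\in D$ for all $\sigma\in\prod_{i<n}\Lambda_r(k_i)$.
\end{lemma}

\begin{proof}
There are finitely many $\sigma$ and $D$ is open. So by the preceding observations, it suffices to treat one $\sigma$ at a time. Choose $t\le r^\sigma$ in $D$. Then $\min C_t\ge k_n$, so $t$ has no free cells in the columns below $k_n$. Form $r'$ from $t$ by restoring the marked points $k_0,\dots,k_{n-1}$, with the states they have in $r$, and by writing $*$ in those cells of $a_r\times[0,k_n)$ that are free in $r$. Then $r'$ is a condition and $(r')^\sigma=t$.

Let $x\in[r']$. On $a_r\times[0,k_n)$ it agrees with an element of $[r]$ by construction. On $a_r\times[k_n,\omega)$ it agrees with an element of $[t]$, and hence with an element of $[r]$. Thus, $r'\le r$, and so $r'\le_n r$.
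\end{proof}

\begin{lemma}\label{lem: fusion}
Let $r\in\PP$, let $E\subseteq a_r\cup\{\kappa\}$ be finite, and let $D_0,D_1,\dots$ be open and dense below $r$. Then there is $r^*\le r$, with marked points $k_0<k_1<\cdots$ and sets of states $\Lambda_n=\Lambda_{r^*}(k_n)$, such that
\begin{enumerate}
\item $E\subseteq\Lambda_0\subseteq\Lambda_1\subseteq\cdots$;
\item $(r^*)^\sigma\in D_0\cap\dots\cap D_{k_n}$ for all $n$ and all $\sigma\in\Lambda_0\times\dots\times\Lambda_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct conditions $r_0=r$ and $r_{n+1}\le_n r_n$, and enumerate each support as soon as it appears. Suppose $r_n$ is given, and that its first $n$ marked points are $k_0,\dots,k_{n-1}$, with sets of states $\Lambda_0,\dots,\Lambda_{n-1}$. Let $E_n$ consist of the elements of $E,\Lambda_0,\dots,\Lambda_{n-1}$, together with the first $n$ enumerated elements of each of $a_{r_0},\dots,a_{r_n}$. By (P4), there is a later marked point $k_n$ of $r_n$ for which $\Lambda_n:=\Lambda_{r_n}(k_n)$ contains $E_n$. Fix the state $0$ at all marked points below $k_n$ other than $k_0,\dots,k_{n-1}$. Then apply Lemma~\ref{lem: step}, with $n+1$ in place of $n$ and with $D=D_0\cap\dots\cap D_{k_n}$, to obtain $r_{n+1}$.

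Let $r^*$ have support $\bigcup_n a_{r_n}$, marked points $k_n$, and sets of states $\Lambda_n$. Let $f_{r^*}(\alpha,j)$ be the eventual value of $f_{r_m}(\alpha,j)$, which exists by Remark~\ref{rem: basic}(3). For $m>n$ we have $r_m\le_{n+1}r_{n+1}$. So the free cells in the block of $k_n$ are the same in $r^*$ as in each such $r_m$. This gives (P3), while (P1) and (P2) are clear. The choice of the sets $E_n$ gives (P4) and (1).

Let $x\in[r^*]$. For each $m\ge1$, the restriction of $x$ to $a_{r_m}\times[0,k_{m-1})$ agrees with an element of $[r_m]$. Hence, for each $l$, the restriction of $x$ to $a_{r_l}\times\omega$ agrees with elements of $[r_l]$ on arbitrarily long initial segments of columns, so it belongs to $[r_l]$. Also $C_{r^*}\subseteq C_{r_l}$. Therefore, $r^*\le_{n+1}r_{n+1}$ for all $n$. Since the sets $D_j$ are open, (2) follows.
\end{proof}

\section{The ultrafilters $p$ and $q_\gamma$}

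We now define the points of $\omega^*$ that will play the role of the ordinals of uncountable cofinality in $\omega_2+1$. Let $\Gamma$ be the set of all $\gamma<\kappa$ that have cofinality $\omega_1$ in $V$.

\begin{lemma}\label{lem: filter}
Let $\gamma\in\Gamma\cup\{\kappa\}$. The sets
\[
(C_r\cap A_\alpha)\setminus A_\gamma\qquad(r\in G,\ \alpha<\gamma)
\]
form a base of a free filter on $\omega$.
\end{lemma}

\begin{proof}
Let $r_1,r_2\in G$ and $\alpha_1\le\alpha_2<\gamma$. Choose an $\{\alpha_1,\alpha_2\}$-ready $r\in G$ below $r_1$ and $r_2$. By Lemma~\ref{lem: generic}(2), $C_r\cap A_{\alpha_2}\subseteq A_{\alpha_1}$. So the set given by $r$ and $\alpha_2$ is contained in the sets given by $r_1,\alpha_1$ and by $r_2,\alpha_2$.

Next, let $r\in G$ and $\alpha<\gamma$. Each condition below $r$ has an $\{\alpha,\gamma\}$-ready extension. Fixing the state $\gamma$ at the least marked point $k$ of this extension forces $k\in(C_r\cap A_\alpha)\setminus A_\gamma$. Thus, the sets are nonempty. The filter is free because $\min C_r$ is unbounded as $r$ ranges over $G$.
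\end{proof}

\begin{definition}
For $\gamma\in\Gamma\cup\{\kappa\}$, let $q_\gamma$ be the filter of Lemma~\ref{lem: filter}, and set $p=q_\kappa$.
\end{definition}

The sets $C_r\cap A_\alpha$, with $r\in G$ and $\alpha<\kappa$, form a base of $p$. If $\gamma\in\Gamma$, then $A_\gamma\in p$ and $\omega\setminus A_\gamma\in q_\gamma$, so $q_\gamma\ne p$.

Whether a marked point belongs to a given subset of $\omega$ may depend on the generic states at all marked points. In the next lemma we use fusion to remove the dependence on later states, and Lemma~\ref{lem: words} to remove the dependence on earlier ones.

\begin{lemma}\label{lem: homogeneous}
Let $\dot S$ be a name for a subset of $\omega$, let $\gamma\le\kappa$, and let $r\in\PP$. Then there is a $\{\gamma\}$-ready $r'\le r$ such that $r'$ forces the set
\[
H=\{k\in C_{r'}\mid s_{r'}(k)=\gamma\}
\]
to be contained in $\dot S$, or $r'$ forces $H$ to be disjoint from $\dot S$.
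\end{lemma}

\begin{proof}
We may assume that $\gamma\in a_r\cup\{\kappa\}$. Apply Lemma~\ref{lem: fusion} with $E=\{\gamma\}$, taking for $D_j$ the set of conditions that decide whether $j\in\dot S$. We obtain $r^*\le r$, with marked points $k_n$ and increasing sets of states $\Lambda_n\ni\gamma$, such that $(r^*)^\sigma$ decides whether $k_n\in\dot S$ for each $\sigma\in\Lambda_0\times\dots\times\Lambda_n$.

Let $\Sigma=\bigcup_n\Lambda_n=a_{r^*}\cup\{\kappa\}$. For a finite or infinite word $z=z_0z_1\cdots$ over $\Sigma$, let $\widehat z$ be obtained by replacing each letter $z_n\notin\Lambda_n$ by $0$. For a word $z$ of length $n$, let $\sigma$ be $\widehat z$ followed by $\gamma$. Set $c(z)=1$ if $(r^*)^\sigma$ forces $k_n\in\dot S$, and $c(z)=0$ if it forces $k_n\notin\dot S$. Lemma~\ref{lem: words}, with $\Sigma_n=\Lambda_n$, gives a color $i$ and words $u,w_0,w_1,\dots$.

Consider the infinite word $y=u\,w_0w_1\cdots$, and let $n_m$ be the position in $y$ at which $w_m$ begins. Then $n_m\ge m$ and $y_{n_m}=v$. Define $r'$ as follows. Its support is $a_{r^*}$, its marked points are the $k_{n_m}$, and its set of states at $k_{n_m}$ is $\Lambda_m$. If $y_n=v$, then the cells in the $r^*$-block of $k_n$ are left unchanged. If $y_n\in\Sigma$, then the free cells in this block are filled according to the state $y_n$ when $y_n\in\Lambda_n$, and according to the state $0$ otherwise. Since $\Lambda_m\subseteq\Lambda_{n_m}$ and the sets $\Lambda_m$ increase to $\Sigma$, we see that $r'$ is a $\{\gamma\}$-ready condition.

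Let $(s_0,s_1,\dots)$ be a selection for $r'$, and let $z=u\,w_0(s_0)w_1(s_1)\cdots$. Each occurrence of $v$ in $w_m$ is at a position $n\ge m$, where $s_m\in\Lambda_m\subseteq\Lambda_n$. So passing from $z$ to $\widehat z$ does not change the substituted letters. Consequently, the selection $(s_0,s_1,\dots)$ for $r'$ and the selection $\widehat z$ for $r^*$ determine the same matrix. In particular, $r'\le r^*$.

Suppose that $r'\in G$, and let $s_0,s_1,\dots$ be its generic states. Let $m$ be such that $s_m=\gamma$, and set $z=u\,w_0(s_0)\cdots w_{m-1}(s_{m-1})$. This word has length $n_m$ and color $i$. By the previous paragraph, the generic states of $r^*$ at $k_0,\dots,k_{n_m}$ form the sequence $\sigma$ consisting of $\widehat z$ followed by $\gamma$. By Lemma~\ref{lem: generic}(1), $(r^*)^\sigma\in G$. Thus, $k_{n_m}$ belongs to the interpretation of $\dot S$ iff $i=1$.
\end{proof}

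\begin{theorem}\label{thm: ultra}
For each $\gamma\in\Gamma\cup\{\kappa\}$, the filter $q_\gamma$ is an ultrafilter in $V[G]$.
\end{theorem}

\begin{proof}
Let $\dot S$ be a name for a subset of $\omega$ and let $r\in\PP$. Take $r'$ and $H$ as in Lemma~\ref{lem: homogeneous}. Since $\gamma$ has uncountable cofinality in $V$, there is $\delta$ with $\sup(a_{r'}\cap\gamma)<\delta<\gamma$. The least element of $a_{r'}\cup\{\kappa\}$ above $\delta$ is $\gamma$, so $r''=r'+\delta$ is defined, and it is $\{\delta,\gamma\}$-ready.

Suppose that $r''\in G$ and $k\in(C_{r''}\cap A_\delta)\setminus A_\gamma$. By Lemma~\ref{lem: generic}(2), $\delta<s_{r''}(k)\le\gamma$. The only state in this interval is $\gamma$. Hence, $s_{r'}(k)=\gamma$, and so $k\in H$. Therefore, $r''$ forces that $H\in q_\gamma$, and thus that $\dot S$ or its complement is in $q_\gamma$. As $r$ was arbitrary, the theorem follows.
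\end{proof}

\section{Closed sets accumulating at $p$}

The aim of this section is to verify condition (3) of Proposition~\ref{prop: translation} for $p$. The key step is that the part of a condition below $\gamma$ can be strengthened at will, after which $A_\gamma$ can still be made small.

\begin{definition}
Let $\gamma\in\Gamma$ and let $r=(a,C,\Lambda,f)$ be a condition.
\begin{enumerate}
\item The \emph{restriction} $r\rest\gamma$ has support $a\cap\gamma$, marked points $C$, states $(\Lambda(k)\cap\gamma)\cup\{\kappa\}$, and the rows of $f$ below $\gamma$.
\item We call $r$ \emph{prepared at $\gamma$} if $a\cap\gamma$ has a largest element $\delta$ and $r$ is $\{\delta,\gamma\}$-ready.
\end{enumerate}
\end{definition}

On the rows below $\gamma$, all states $s\ge\gamma$ have the same effect as $\kappa$. So $[r\rest\gamma]$ consists of the restrictions of the elements of $[r]$. Consequently, if $r\le r_0$ and $a_{r_0}\subseteq\gamma$, then $r\rest\gamma\le r_0$. The conditions prepared at $\gamma$ are dense: first pass to a $\{\gamma\}$-ready condition, and then add a row $\delta$ with $\sup(a\cap\gamma)<\delta<\gamma$.

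\begin{lemma}\label{lem: amalgamation}
Let $\gamma\in\Gamma$ and let $r$ be prepared at $\gamma$. Suppose $t\le r\rest\gamma$, $a_t\subseteq\gamma$, and $\xi\in a_t$. Then $r$ and $t$ have a common extension that forces
\[
C_r\cap A_\gamma\subseteq C_t\cap A_\xi.
\]
\end{lemma}

\begin{proof}
Let $\delta=\max(a_r\cap\gamma)$. Fixing finitely many states of $t$ does not change $a_t$ and only shrinks $C_t$, so we may assume that $t$ is $\{\delta,\xi\}$-ready. Note that $C_t\subseteq C_r$.

Define $r'$ to have support $a_t\cup(a_r\setminus\gamma)$, marked points $C_t$, and states
\[
\Lambda_{r'}(k)=(\Lambda_t(k)\cap\gamma)\cup(\Lambda_r(k)\setminus\gamma)\qquad(k\in C_t).
\]
The rows of $r'$ below $\gamma$ are those of $t$. Its rows $\alpha\ge\gamma$ are those of $r$, except that the free cells in the $r$-blocks of the points of $C_r\setminus C_t$ are replaced by $0$. For $k\in C_t$, the $r$-block of $k$ is contained in the $r'$-block of $k$. Axioms (P1)--(P4) are inherited from $r$ and $t$. Since the states $s\ge\gamma$ act on the rows of $t$ as $\kappa$ does, $r'\le t$.

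To see that $r'\le r$, let $s$ be a selection for $r'$ and let $x$ be its matrix. As $r'\le t\le r\rest\gamma$, the restriction of $x$ to $(a_r\cap\gamma)\times\omega$ is the matrix of a selection $\bar s$ for $r\rest\gamma$. Call $k\in C_r$ \emph{high} if $k\in C_t$ and $s(k)\ge\gamma$. Suppose $k$ is high. The cell $(\delta,k)$ is free in both $r'$ and $r\rest\gamma$, so
\[
\tv{\delta<\bar s(k)}=x(\delta,k)=\tv{\delta<s(k)}=1.
\]
Since $\delta$ is the largest element of $a_r\cap\gamma$, this gives $\bar s(k)=\kappa$. Now define a selection $s^*$ for $r$ by
\[
s^*(k)=
\begin{cases}
s(k)&\mbox{if $k$ is high},\\
\min\{\bar s(k),\gamma\}&\mbox{otherwise}.
\end{cases}
\]
Here $s^*(k)\in\Lambda_r(k)$ because $\gamma\in\Lambda_r(k)$. In both cases $s^*(k)$ acts on the rows below $\gamma$ as $\bar s(k)$ does. Let $(\alpha,j)$ be a free cell of $r$ in the block of $k$, with $\alpha\ge\gamma$. If $k$ is high, then $x(\alpha,j)=\tv{\alpha<s(k)}=\tv{\alpha<s^*(k)}$. Otherwise, $x(\alpha,j)=0=\tv{\alpha<s^*(k)}$. Thus, $x\rest(a_r\times\omega)$ is the matrix of $s^*$, and so $r'\le r$.

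Finally, suppose that $r'\in G$ and $k\in C_r\cap A_\gamma$. The cell $(\gamma,k)$ is free in $r$, and it was not replaced by $0$. So $k\in C_t$. As $r'$ is $\{\xi,\gamma\}$-ready, Lemma~\ref{lem: generic}(2) gives $s_{r'}(k)>\gamma>\xi$, and hence $k\in A_\xi$.
\end{proof}

The next lemma is where $\CH$ is used.

\begin{lemma}\label{lem: closing}
In $V$, let $h$ assign a countable set of conditions to each condition. Then there is a closed unbounded set $K\subseteq\kappa$ such that, if $\gamma\in K\cap\Gamma$ and $a_r\subseteq\gamma$, then $a_t\subseteq\gamma$ for all $t\in h(r)$.
\end{lemma}

\begin{proof}
By $\CH$, for each $\zeta<\kappa$ there are at most $\aleph_1$ conditions $r$ with $a_r\subseteq\zeta$. So there is $g(\zeta)<\kappa$ that bounds the supports of all members of $h(r)$ for all such $r$. Let $K$ be the set of ordinals closed under $g$. If $\gamma\in K\cap\Gamma$ and $a_r\subseteq\gamma$, then $a_r\subseteq\zeta$ for some $\zeta<\gamma$, and $g(\zeta)<\gamma$.
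\end{proof}

\begin{theorem}\label{thm: club}
In $V[G]$, let $F$ be a closed subset of $\bw$ that accumulates at $p$. Then there is a closed unbounded set $K\subseteq\kappa$ in $V$ such that $q_\gamma\in F$ for all $\gamma\in K\cap\Gamma$.
\end{theorem}

\begin{proof}
Let $\dot F$ be a name for $F$, and let $r_0\in G$ force that $\dot F$ is closed and accumulates at $p$. We work in $V$.

Let $r\le r_0$ and $\alpha\in a_r$. Then $r$ forces that $C_r\cap A_\alpha\in p$. So it forces that some $y\in\dot F\setminus\{p\}$ contains $C_r\cap A_\alpha$, and that some member of the base of $p$ is not in $y$. The sets of marked points shrink when conditions are extended. Hence, we can choose $t=t(r,\alpha)\le r$ and $\xi=\xi(r,\alpha)\in a_t$ such that
\begin{equation}\label{eq: meets}
t\Vdash\ \dot F\cap\overline{(C_r\cap A_\alpha)\setminus(C_t\cap A_\xi)}\ne\varnothing.
\end{equation}
Set $h(r)=\{t(r,\alpha)\mid\alpha\in a_r\}$ for $r\le r_0$, and $h(r)=\varnothing$ otherwise. Let $K$ be given by Lemma~\ref{lem: closing}, with the ordinals $\le\sup a_{r_0}$ removed. We show that $r_0$ forces $q_\gamma\in\dot F$ for each $\gamma\in K\cap\Gamma$.

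Suppose not. Since $\dot F$ is forced to be closed, some extension of $r_0$ forces a basic neighborhood of $q_\gamma$ to miss $\dot F$. So there are $r\le r_0$ and $\alpha\in a_r\cap\gamma$ such that
\begin{equation}\label{eq: misses}
r\Vdash\ \dot F\cap\overline{(C_r\cap A_\alpha)\setminus A_\gamma}=\varnothing.
\end{equation}
This remains true when $r$ is replaced by an extension, so we may assume that $r$ is prepared at $\gamma$.

The condition $r\rest\gamma$ is below $r_0$, has the same marked points as $r$, and has $\alpha$ in its support. Let $t=t(r\rest\gamma,\alpha)$ and $\xi=\xi(r\rest\gamma,\alpha)$. Then \eqref{eq: meets} holds, and $a_t\subseteq\gamma$ because $\gamma\in K\cap\Gamma$. By Lemma~\ref{lem: amalgamation}, some common extension of $r$ and $t$ forces $C_r\cap A_\gamma\subseteq C_t\cap A_\xi$. It therefore forces
\[
(C_r\cap A_\alpha)\setminus(C_t\cap A_\xi)\subseteq(C_r\cap A_\alpha)\setminus A_\gamma.
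\]
This contradicts \eqref{eq: meets} and \eqref{eq: misses}.
\end{proof}

\begin{theorem}\label{thm: normal}
In $V[G]$, the spaces $\bw\setminus\{p\}$ and $\omega^*\setminus\{p\}$ are normal, $p$ is not a butterfly point, and $\varepsilon_p$ is a normal de Vries extension.
\end{theorem}

\begin{proof}
Let $F_1$ and $F_2$ be closed subsets of $\bw$ that accumulate at $p$, and let $K_1,K_2\in V$ be given by Theorem~\ref{thm: club}. Since $\Gamma$ is stationary in $V$, there is $\gamma\in K_1\cap K_2\cap\Gamma$. Then $q_\gamma\in F_1\cap F_2$ and $q_\gamma\ne p$. Now apply Proposition~\ref{prop: translation}.
\end{proof}

\section{Cardinals and selectivity}

It remains to prove the assertions of Theorem~\ref{thm: main} about cardinals and about the type of the ultrafilter $p$.

\begin{lemma}\label{lem: cardinals}
\begin{enumerate}
\item[]
\item If $g:\omega\to V$ belongs to $V[G]$, then there is a sequence $(Z_n)\in V$ of finite sets with $g(n)\in Z_n$ for all $n$.
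\item $\PP$ has the $\aleph_2$-chain condition.
\item $\PP$ preserves cardinals, and $2^{\aleph_0}=\aleph_2$ in $V[G]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Let $\dot g$ be a name for $g$. Apply Lemma~\ref{lem: fusion} to the sets of conditions that decide $\dot g(j)$. This shows that, for densely many $r^*$, each $(r^*)^\sigma$ with $\sigma$ of length $n+1$ decides $\dot g(n)$. Choose such an $r^*\in G$, and let $Z_n$ be the finite set of values so decided. By Lemma~\ref{lem: generic}(1), $g(n)\in Z_n$.

(2). Let $\mathcal A$ be a maximal antichain. For each $r$, choose $t(r)\le r$ that lies below a member of $\mathcal A$. Apply Lemma~\ref{lem: closing} to $h(r)=\{t(r)\}$, and fix $\gamma\in K\cap\Gamma$. Let $r_0\in\mathcal A$, and let $r\le r_0$ be prepared at $\gamma$. By Lemma~\ref{lem: amalgamation}, $r$ is compatible with $t(r\rest\gamma)$. So the member of $\mathcal A$ above $t(r\rest\gamma)$ is $r_0$, and hence $a_{r_0}\subseteq\gamma$. By $\CH$, there are only $\aleph_1$ conditions with support in $\gamma$.

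(3). By (1), $\aleph_1$ is preserved, and by (2) so are all larger cardinals. The proof of (1) shows that each $g:\omega\to\{0,1\}$ in $V[G]$ is determined by $G$, a condition $r^*$, and a ground model function from finite sequences of states of $r^*$ to $\{0,1\}$. There are $\aleph_2^{\aleph_0}=\aleph_2$ such pairs in $V$, so $2^{\aleph_0}\le\aleph_2$. If $\gamma<\gamma'$ are in $\Gamma$, then $A_\gamma\in q_{\gamma'}$ and $A_{\gamma'}\notin q_{\gamma'}$. Thus, the sets $A_\gamma$ with $\gamma\in\Gamma$ are distinct, and $2^{\aleph_0}=\aleph_2$.
\end{proof}

We recall that a free ultrafilter is a \emph{$P$-point} if each of its countable subfamilies has a pseudo-intersection in the ultrafilter. It is a \emph{$Q$-point} if, for each partition of $\omega$ into finite sets, some member of the ultrafilter meets every piece at most once. It is \emph{selective} iff it is both a $P$-point and a $Q$-point.

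\begin{theorem}\label{thm: selective}
In $V[G]$, the ultrafilter $p$ is selective.
\end{theorem}

\begin{proof}
Suppose $r$ forces that $\dot X_j\in p$ for all $j\in\omega$. Let $D_j$ be the set of all $t\le r$ for which there is $\alpha\in a_t$ with $t\Vdash C_t\cap A_\alpha\subseteq\dot X_j$. This set is open and dense below $r$. Let $r^*$ be given by Lemma~\ref{lem: fusion}, and let $\delta<\kappa$ be larger than $\sup a_{r^*}$. Suppose that $r^*+\delta\in G$. For each $j$, some $(r^*)^\sigma$ with $\sigma$ finite belongs to $G\cap D_j$. So there is $\alpha\in a_{r^*}$ for which $C_{r^*}\cap A_\alpha$ is almost contained in the interpretation $X_j$ of $\dot X_j$. By (P4) and Lemma~\ref{lem: generic}(2), applied to $r^*+\delta$, the set $C_{r^*}\cap A_\delta$ is almost contained in $A_\alpha$. Therefore, $C_{r^*}\cap A_\delta\in p$ is a pseudo-intersection of the sets $X_j$. By density, $p$ is a $P$-point.

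Now consider a partition of $\omega$ into finite sets in $V[G]$. By Lemma~\ref{lem: cardinals}(1), there is $g:\omega\to\omega$ in $V$ such that $g(k)$ bounds the piece containing $k$, for each $k$. By density, there is $r\in G$ such that $g(k)<k'$ whenever $k<k'$ are in $C_r$. Then $C_r\in p$ meets every piece at most once. Thus, $p$ is a $Q$-point.
\end{proof}

Theorem~\ref{thm: main} follows from Theorem~\ref{thm: normal}, Lemma~\ref{lem: cardinals}(3), and Theorem~\ref{thm: selective}.

\begin{corollary}
If $\ZFC$ is consistent, then each of the following statements is independent of $\ZFC$.
\begin{enumerate}
\item $\bw\setminus\{p\}$ is normal for some $p\in\omega^*$.
\item $\omega^*\setminus\{p\}$ is normal for some $p\in\omega^*$.
\item Some point of $\omega^*$ is not a butterfly point.
\item The de Vries algebra $(\wp(\omega),\subseteq)$ has a non-compact de Vries extension that is both normal and minimal.
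\end{enumerate}
\end{corollary}

\begin{proof}
All four statements hold in $V[G]$ by Theorem~\ref{thm: normal}. Under $\CH$, statement (2) fails \cite{Raj72,War72}, and so (1) and (4) fail by Proposition~\ref{prop: translation}. The negation of (3) is consistent by \cite{BvD90}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item[]
\item Each basic set $C_r\cap A_\alpha$ of $p$ belongs to $q_\gamma$ for all $\gamma\in\Gamma$ above $\alpha$. So the points $q_\gamma$ converge to $p$, and $p$ has character $\aleph_2$. On the other hand, each $q_\gamma$ with $\gamma\in\Gamma$ is generated by $\aleph_1$ sets, because the sets $C_r$ belong to $V$.
\item Since $\aleph_2$ is preserved, Theorem~\ref{thm: club} gives more than normality. In $V[G]$, the intersection of any $\aleph_1$ non-compact closed subsets of $\bw\setminus\{p\}$ contains $q_\gamma$ for unboundedly many $\gamma$, and so is again non-compact.
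\item Permutations of $\omega$ carry $p$ into every nonempty clopen subset of $\omega^*$. Hence, in $V[G]$ the points $x$ for which $\bw\setminus\{x\}$ is normal are dense in $\omega^*$. By \cite{BS80}, they can never be all of $\omega^*$.
\end{enumerate}
\end{remark}

\end{document}
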